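\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\LL}{\mathscr L}
\newcommand{\gs}{\mathring g}
\newcommand{\cf}{\frac{4}{n-2}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\title{Conformal Green functions and the Yamabe flow\\ for metrics of Sobolev regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
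We prove Hamilton's conjecture on the Yamabe flow for Riemannian metrics of class $W^{1,s}$, $s>n$, on closed manifolds of every dimension $n\geq3$. The flow has a unique global solution, which converges in $W^{1,s}$ to a metric of constant scalar curvature, whatever the initial energy. The main step is to show that every sufficiently concentrated bubble can be corrected so that its energy does not exceed that of the round sphere, although the associated asymptotically Euclidean metric need not have an ADM mass.
\end{abstract}

\tableofcontents

\section{Introduction}

Metrics with few derivatives arise in weak formulations of the positive mass theorem \cite{LL} and as initial data for the Einstein equations \cite{Max}, and the Yamabe problem has recently been taken up for them \cite{Zh,ACR1,ACR2}. Its parabolic counterpart is the normalized Yamabe flow
\begin{equation}\label{flow}
\partial_tg(t)=-\bigl(R_{g(t)}-r(t)\bigr)g(t),
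\end{equation}
where $r(t)$ is the mean value of the scalar curvature $R_{g(t)}$. Hamilton introduced this flow and conjectured that it always converges; see \cite{BM}. This paper answers the following.

\begin{question}
Let $g_0$ be a $W^{1,s}$-Riemannian metric with $s>n$ on a closed manifold $M$ of dimension $n\geq3$. Does \eqref{flow} have a global solution issuing from $g_0$, and does it converge to a metric of constant scalar curvature?
\end{question}

Such metrics are H\"older continuous and their curvature is a distribution. They include all Lipschitz metrics and all $W^{2,q}$-metrics with $q>\frac n2$. The flow stays in the conformal class
\[
[\,g_0\,]\doteq\bigl\{u^{\cf}g_0:\ u\in W^{1,s}(M),\ u>0\bigr\},
\]
so it does not smooth the metric, and the smooth theory cannot be applied at positive times. Put $p\doteq\frac{n+2}{n-2}$ and $a_n\doteq4\frac{n-1}{n-2}$. If $g(t)=u^{\cf}g$ has unit volume, \eqref{flow} becomes
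\begin{equation}\label{flowu}
\partial_t(u^p)=\tfrac{n+2}4\bigl(ru^p-\LL_gu\bigr),\qquad \LL_g\doteq-a_n\Delta_g+R_g,\qquad r=E_g(u)\doteq\langle\LL_gu,u\rangle .
\end{equation}
The difficult case is that of a positive Yamabe invariant $\lambda(M,g)\doteq\inf E_g(u)/\|u\|_{L^{p+1}}^2$, since the volume might then concentrate in bubbles as $t\to\infty$.

For smooth metrics, convergence was proved by Chow \cite{Ch} and Ye \cite{Ye} in the locally conformally flat and non-positive cases, and by Schwetlick and Struwe \cite{SS} for $n\leq5$ under an energy bound. Brendle removed this bound \cite{Br1} and then treated $n\geq6$ \cite{Br2}, using the positive mass theorem (PMT). His test functions are built in conformal normal coordinates, from the Taylor polynomial of the metric of degree $[\frac{n-2}2]$.

The flow has also been studied on spaces that are smooth away from singular strata. Bahuaud and Vertman \cite{BV} treated edge metrics of negative Yamabe invariant. In the positive case, Lye and Vertman \cite{LV} proved long-time existence, and Carron, Lye and Vertman \cite{CLV} proved convergence under a low-energy condition. The latter work also analyzes an orbifold of Viaclovsky on which the flow does not converge. We know of no convergence theorem at arbitrary energy for general metrics of positive Yamabe invariant below the class $C^2$, in any dimension.

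On the elliptic side, Zhang \cite{Zh} solved the Yamabe problem for $W^{1,s}$-metrics with $\lambda(M,g)<\lambda(\Sn)$. Avalos, Cogo and Royo Abrego \cite{ACR1} solved it on orientable $3$-manifolds for $W^{2,q}$-metrics with $q>3$, and for $q>2$ under a condition on the Cotton tensor \cite{ACR2}. The idea of \cite{ACR1} is our starting point. One moves to a conformal gauge with continuous scalar curvature, controls the conformal Green function by scale-invariant estimates, decompactifies at its pole, and applies a PMT for rough metrics to give a sign to the energy of a large bubble.

\subsection{Main results}

The answer to the Question is affirmative. Solutions are understood as in Definition \ref{defflow}, and we normalize the volume to one.

\begin{lettertheorem}\label{A}
Let $M$ be a smooth, closed, connected manifold of dimension $n\geq3$ and let $g_0$ be a $W^{1,s}$-Riemannian metric on $M$ with $s>n$. Then the Yamabe flow issuing from $g_0$ has a unique solution $g(t)$, $t\in[0,\infty)$. For each $t>0$ the metric $g(t)$ lies in $[\,g_0\,]$ and has bounded scalar curvature. As $t\to\infty$, it converges in $W^{1,s}$ to a metric of constant scalar curvature. If $g_0\in W^{2,q}$ with $q>\frac n2$, the convergence holds in $W^{2,q}$.
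\end{lettertheorem}

No energy, orientability or spin assumption is made. The limit also answers the existence question raised in \cite{ACR1}. We do not treat the endpoint $s=n$.

As in \cite{Br1}, convergence follows from a one-sided \L ojasiewicz inequality that remains valid in the presence of bubbles; see \cite{JXZ} for recent inequalities of this kind on Euclidean domains. When $\lambda(M,g)>0$, we give $H^1(M)\doteq W^{1,2}(M)$ the norm $\|u\|\doteq E_g(u)^{1/2}$ and set
\[
J_g(u)\doteq\frac12E_g(u)-\frac1{p+1}\int_Mu_+^{p+1}\,d\mu_g .
\]

\begin{lettertheorem}\label{B}
Let $M$ be as in Theorem \ref{A} and let $g$ be a $W^{1,s}$-Riemannian metric with $s>n$ and $\lambda(M,g)>0$. For every $c\in\RR$ there is $\theta\in(0,1)$ such that
\[
J_g(u)-c\leq\|J_g'(u)\|^{1+\theta}
\]
for all non-negative $u\in H^1(M)$ with $|J_g(u)-c|+\|J_g'(u)\|\leq\theta$.
\end{lettertheorem}

Two difficulties stand between \cite{ACR1} and Theorem \ref{B}. First, minimization requires a single good bubble, placed wherever is convenient. The flow chooses its own points and scales, so an energy inequality is needed for all of them. Second, the decompactified metric decays only like $|z|^{-(1-n/s)}$. For $n\geq4$ this is always slower than the rate $\frac{n-2}2$ required for the ADM mass, and there is no Taylor polynomial to work with.

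We resolve this in Theorem \ref{onebubble}. The bubble makes most of $M$ look like a round sphere, on which we put the metric in transverse-traceless form by a diffeomorphism. If the remaining perturbation has large Dirichlet energy, the second variation of the total scalar curvature lowers the energy of the bubble. Otherwise there is a long neck on which the perturbation is small, and we cut there and apply the PMT. The Green function then makes the inequality strict. The alternative between a local term and the mass is modeled on \cite{Br2}, where the gauge is fixed to first order for a Taylor polynomial. Here it is fixed exactly, and no mass is ever attached to the original metric.

The interaction of several bubbles is estimated along the lines of \cite{BC,Br1}. Our corrected bubbles solve the Yamabe equation up to a factor $1+o(1)$, so this step needs no expansion of the metric either.

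\subsection{Outline of the paper}

Section \ref{sec2} recalls the conformal Laplacian of a Sobolev metric, the conformal gauge and the PMT. Section \ref{sec3} contains the analysis of bubbles and the second variation on the sphere. The energy inequality for one bubble is proved in Section \ref{sec4}, and Theorems \ref{B} and \ref{A} in Section \ref{sec5}. The appendix constructs the transverse-traceless gauge.

\section{Preliminaries}\label{sec2}

Throughout, $M$ is closed and connected, $s>n\geq3$, $\alpha\doteq1-\frac ns$ and $2^*\doteq p+1$. Integrals over $M$ are taken with respect to $d\mu_g$.

\subsection{The conformal Laplacian of a Sobolev metric}

In a chart, $R_g\sqrt{\det g}=\partial_k\bigl(\mathbf b^k(g)[\partial g]\bigr)+\mathbf c(g)[\partial g,\partial g]$, where $\mathbf b$ and $\mathbf c$ depend smoothly on $g$. For $g\in C^0\cap W^{1,n}$ we therefore define $\LL_g$ through the bilinear form $E_g(u,v)$ with local density
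\begin{equation}\label{density}
a_n\sqrt{\det g}\,g^{ij}\partial_iu\,\partial_jv-\mathbf b^k(g)[\partial g]\,\partial_k(uv)+\mathbf c(g)[\partial g,\partial g]\,uv ,
\end{equation}
and write $E_g(u)=E_g(u,u)$. By the inequalities of H\"older and Sobolev, $g\mapsto E_g$ is a smooth map from $C^0\cap W^{1,n}$ to the bounded forms on $H^1$. The same holds on a Euclidean end, with the norms $\|g\|_{L^\infty}+\|\partial g\|_{L^n}$ and $\|du\|_{L^2}+\|u\|_{L^{2^*}}$. By smooth approximation,
\begin{equation}\label{cov}
E_{f^{4/(n-2)}g}(u,v)=E_g(fu,fv),\qquad E_{\Phi_*g}(u,v)=E_g(u\circ\Phi,v\circ\Phi)
\end{equation}
for positive $f\in C^0\cap W^{1,n}$ and diffeomorphisms $\Phi\in C^1\cap W^{2,n}$. In particular, Theorems \ref{A} and \ref{B} do not depend on the background metric chosen in the conformal class.

\subsection{The conformal gauge and the Green function}

The following gauge is the one used in \cite{Max,ACR1}.

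\begin{lemma}\label{gauge}
Let $g\in W^{1,s}$. If $\lambda(M,g)>0$, some metric in $[\,g\,]$ has continuous positive scalar curvature. If $\lambda(M,g)\leq0$, some metric in $[\,g\,]$ has constant non-positive scalar curvature.
\end{lemma}

\begin{proof}
The second statement is Zhang's theorem \cite{Zh}. For the first, let $\varphi\geq0$ be a first eigenfunction of $E_g$, with eigenvalue $\mu>0$. By \eqref{density} it solves locally
\[
-\partial_i(A^{ij}\partial_j\varphi+b^i\varphi)+b^i\partial_i\varphi+c\varphi=0,\qquad A\in C^{0,\alpha},\quad b\in L^s,\quad c\in L^{s/2}.
\]
Hence $\varphi$ is continuous and positive \cite{Tr}. We have $\partial_i(b^i\varphi),c\varphi\in W^{-1,s}$. If $d\varphi\in L^l$, the $W^{1,l}$-estimates for continuous coefficients therefore lower $\frac1l$ by $\frac1n-\frac1s$, until $l=s$ is reached. By \eqref{cov}, $\varphi^{\cf}g$ has scalar curvature $\mu\varphi^{1-p}$.
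\end{proof}

We say that such a metric is \emph{in gauge}. Then $\LL=\LL_g$ is a divergence-form operator with H\"older coefficients and a continuous potential, and the following facts are standard. The local ones hold uniformly under blow-up of the metric.
\begin{itemize}
\item[(L1)] The Harnack and weak Harnack inequalities hold, and so do the local and global forms of $\|u\|_{C^{1,\alpha}}\leq C(\|\LL u\|_{L^\infty}+\|u\|_{L^2})$ \cite[Chapter 8]{GT}.
\item[(L2)] Solutions $u\in H^1$ of $|\LL u|\leq C(|u|^p+1)$ are locally bounded, uniformly over families for which $|u|^{2^*}$ is equi-integrable \cite{BK}.
\item[(L3)] If $\lambda(M,g)>0$, then $\LL$ has a positive Green function $G_o(x)$ comparable to $d(o,x)^{2-n}$ \cite{GW}.
\end{itemize}
Of the expansion in \cite[Section 4]{ACR1} we need only the leading term, and a scaling argument as in that paper gives it for our metrics.

\begin{lemma}\label{green}
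Let $g$ be in gauge with $\lambda(M,g)>0$. In coordinates centered at $o$ with $g_{ij}(0)=\delta_{ij}$, the function $|x|^{n-2}G_o(x)$ has a positive limit as $x\to0$.
\end{lemma}

\begin{proof}
By (L3) and (L1), the functions $\varrho^{n-2}G_o(\varrho x)$ are $O(|x|^{2-n})$, have gradient $O(|x|^{1-n})$, and are precompact in $C^1_{loc}(\RR^n\setminus\{0\})$. Any limit as $\varrho\to0$ decays and solves $-a_n\Delta G=\delta_0$, so it is the fundamental solution.
\end{proof}

\subsection{The positive mass theorem}

We use the PMT only in the following smooth form.

\begin{theorem}\label{pmt}
Let $(N,\gamma)$ be a smooth, complete, connected, scalar-flat $n$-manifold. Suppose that the complement of a compact set is the exterior of a ball in $\RR^n$, with $\gamma=F^{\cf}\delta$ and $F=1+A|z|^{2-n}+O(|z|^{1-n})$. Then $A\geq0$.
\end{theorem}

This is due to Schoen and Yau \cite{SY1} for $n\leq7$ and to Witten \cite{Wi} for spin manifolds. For all $n$, see Schoen and Yau \cite{SY2} and Brendle and Wang \cite[Corollary 1.6]{BW}. The latter statement assumes $R>0$, which an arbitrarily small conformal change achieves.

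The variational form below goes back to Hermann and Humbert \cite{HH}. On a manifold $N$ with one Euclidean end, let $\dot H^1(N)$ be the completion of $C_c^\infty(N)$ for the Dirichlet norm $\|\cdot\|_*$.

\begin{lemma}\label{varpmt}
Let $\gamma\in C^0\cap W^{1,n}_{loc}$ be a metric on $N$ that is Euclidean outside a compact set, and suppose that $E_\gamma$ is coercive on $\dot H^1(N)$. Then the solution $\phi_0\in\dot H^1(N)$ of $E_\gamma(1+\phi_0,\cdot)=0$ satisfies $E_\gamma(1+\phi_0)\leq0$.
\end{lemma}

\begin{proof}
The number $E_\gamma(1+\phi_0)$ is the minimum of $E_\gamma(1+\phi)$ over $\dot H^1(N)$. It is continuous under compactly supported perturbations in $C^0\cap W^{1,n}$, so we may assume that $\gamma$ is smooth. Then $F=1+\phi_0$ solves $\LL_\gamma F=0$, and $F=1+A|z|^{2-n}+O(|z|^{1-n})$. Testing with $F_-$ and using the strong maximum principle gives $F>0$. Theorem \ref{pmt} applies to $F^{\cf}\gamma$, and integration by parts gives $E_\gamma(F)=-a_n(n-2)|\mathbb S^{n-1}|A\leq0$.
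\end{proof}

\section{Analytical Results}\label{sec3}

In this section $g$ is in gauge, $\lambda(M,g)>0$ and $J=J_g$.

\subsection{Bubbles and frames}

Let $J_0$ be the functional of the Euclidean metric on $\dot H^1(\RR^n)$, and put
\[
U(y)\doteq\bigl(4n(n-1)\bigr)^{\frac{n-2}4}(1+|y|^2)^{-\frac{n-2}2},\qquad c_*\doteq J_0(U).
\]
Every non-zero, non-negative solution of $-a_n\Delta W=W^p$ in $\dot H^1(\RR^n)$ is obtained from $U$ by a translation and a dilation $W\mapsto\varrho^{-(n-2)/2}W(\cdot/\varrho)$ \cite{CGS}. The positive multiples of these solutions form an $(n+2)$-dimensional manifold $\mathcal B$, on which $J_0\leq c_*$.

The form $J_0''(U)$ is non-positive on $T_U\mathcal B$ and coercive on its orthogonal complement \cite{BE}. We approximate the functions $U^{p-1}Z$, for $Z$ in a basis of $T_U\mathcal B$, by $\zeta_0,\dots,\zeta_{n+1}\in C_c^\infty(\RR^n)$. The map $\Lambda w\doteq(\int\zeta_jw\,dy)_j$ is then an isomorphism $T_U\mathcal B\to\RR^{n+2}$, and for some $c>0$
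\begin{equation}\label{gap}
p\int U^{p-1}w^2\leq(1-c)\,a_n\int|dw|^2\qquad\text{for }w\in\ker\Lambda .
\end{equation}

A \emph{frame} is a sequence $(o_\nu,\eps_\nu)$ with $o_\nu\to o$ in $M$ and $\eps_\nu\to0^+$. Composing a smooth chart around $o$ with a convergent sequence of affine maps, we obtain coordinates $x$, $|x|<2\delta_0$, centered at $o_\nu$ and with $g_{ij}(0)=\delta_{ij}$. Fix a cut-off $\chi_0$ equal to $1$ for $|x|\leq\delta_0$ and set
\[
T_\nu u(y)\doteq\eps_\nu^{\frac{n-2}2}u(\eps_\nu y),\qquad T_\nu^\sharp W(x)\doteq\chi_0(x)\,\eps_\nu^{-\frac{n-2}2}W(x/\eps_\nu),
\]
as well as $B_\nu\doteq T_\nu^\sharp U$ and $\Lambda_\nu\doteq\Lambda T_\nu$. Since $g$ and $R_g$ are continuous, $J'(B_\nu)\to0$. For the same reason, if $w_\nu$ is bounded in $H^1(M)$ and $T_\nu w_\nu\rightharpoonup w$ in $H^1_{loc}$, then
\begin{equation}\label{weak}
w\in\dot H^1(\RR^n),\qquad E_g(w_\nu,T_\nu^\sharp W)\to a_n\int\langle dw,dW\rangle\quad\text{for all }W\in\dot H^1(\RR^n).
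\end{equation}
Two frames are \emph{orthogonal} if $\eps_\nu/\eps_\nu'+\eps_\nu'/\eps_\nu+d(o_\nu,o_\nu')^2/(\eps_\nu\eps_\nu')\to\infty$. In that case $T_\nu'T_\nu^\sharp W\rightharpoonup0$ for every $W$.

\subsection{Palais--Smale sequences}

Struwe's decomposition \cite{Str} holds in our setting.

\begin{lemma}\label{struwe}
Let $u_\nu\geq0$, $J(u_\nu)\to c$ and $J'(u_\nu)\to0$. Along a subsequence,
\[
u_\nu=u_\infty+\sum_{k=1}^mB_{k,\nu}+o(1)\quad\text{in }H^1(M),\qquad c=J(u_\infty)+mc_* .
\]
Here the $m\geq0$ frames are pairwise orthogonal, and $u_\infty$ is either zero or a positive $C^1$ solution of $\LL u=u^p$.
\end{lemma}

\begin{proof}
The sequence is bounded because $J(u)-\frac1{p+1}J'(u)u=\frac1n\|u\|^2$. Its weak limit $u_\infty$ solves the equation, and (L1), (L2) apply to it.

Suppose that $m$ orthogonal frames with $T_{k,\nu}u_\nu\rightharpoonup U$ have been found, and let $r_\nu\doteq u_\nu-u_\infty-\sum B_{k,\nu}$. A bounded sequence in $\dot H^1(\RR^n)$ tends to zero in $L^{2^*}$ if it tends weakly to zero after every sequence of translations and dilations \cite{Ge}. Localizing, we see that if $r_\nu\not\to0$ in $L^{2^*}$, there are points and scales along which $r_\nu$ has a non-zero weak limit. As $r_\nu\rightharpoonup0$ and $T_{k,\nu}r_\nu\rightharpoonup0$, these form a frame orthogonal to the previous ones. The limit is thus also that of $T_\nu u_\nu$. By \eqref{weak} it is a non-negative solution of $-a_n\Delta W=W^p$, and it equals $U$ after the frame is adjusted.

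By \eqref{weak}, each new frame lowers $\lim\|r_\nu\|^2$ by $a_n\int|dU|^2$, so the process stops. Then $r_\nu\to0$ in $L^{2^*}$ and $\|r_\nu\|^2=E_g(u_\nu,r_\nu)+o(1)=\int u_\nu^pr_\nu+o(1)\to0$. The formula for $c$ follows from orthogonality.
\end{proof}

If $u_\infty>0$, let $\varphi_1,\dots,\varphi_N\in C^1(M)$ be a basis of the sum of the eigenspaces of $\LL\varphi=\mu u_\infty^{p-1}\varphi$ with $\mu\leq p$, and put $\Lambda_0w\doteq(\int u_\infty^{p-1}\varphi_iw)_i$. If $u_\infty=0$, put $\Lambda_0\doteq0$. In either case
\begin{equation}\label{gap0}
p\int_Mu_\infty^{p-1}w^2\leq(1-c)\|w\|^2\qquad\text{for }w\in\ker\Lambda_0 .
\end{equation}
Write $\boldsymbol\Lambda_\nu\doteq(\Lambda_0,\Lambda_{1,\nu},\dots,\Lambda_{m,\nu})$.

\begin{lemma}\label{coercive}
Given $u_\infty$ and $m$ orthogonal frames, there are $\tau,c,C>0$ such that for large $\nu$
\[
J''(v)(w,w)\geq c\|w\|^2-C|\boldsymbol\Lambda_\nu w|^2\qquad\text{whenever }\Bigl\|v-u_\infty-\sum B_{k,\nu}\Bigr\|\leq\tau .
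\]
\end{lemma}

\begin{proof}
Otherwise, along a subsequence there are $v_\nu=u_\infty+\sum B_{k,\nu}+o(1)$ and unit vectors $w_\nu$ with $\boldsymbol\Lambda_\nu w_\nu\to0$ and $\liminf p\int(v_\nu)_+^{p-1}w_\nu^2\geq1$. Let $w_0\in\ker\Lambda_0$ and $w_k\in\ker\Lambda$ be weak limits of $w_\nu$ and $T_{k,\nu}w_\nu$. By \eqref{weak} and Bessel's inequality, $\|w_0\|^2+a_n\sum\int|dw_k|^2\leq1$. By orthogonality, $(v_\nu)_+^{p-1}=u_\infty^{p-1}+\sum B_{k,\nu}^{p-1}+o(1)$ in $L^{n/2}$. Hence \eqref{gap} and \eqref{gap0} give the contradiction
\[
1\leq p\int_Mu_\infty^{p-1}w_0^2+\sum_{k=1}^mp\int_{\RR^n}U^{p-1}w_k^2\leq1-c .\qedhere
\]
\end{proof}

\subsection{Corrected bubbles}

Fix one frame and a sequence $\beta_\nu\to\Lambda U$ in $\RR^{n+2}$. With $\tau$ given by Lemma \ref{coercive} for $u_\infty=0$ and $m=1$, the functional $J$ is uniformly convex on
\[
\mathcal S_\nu\doteq\{u\in H^1(M):\ \Lambda_\nu u=\beta_\nu,\ \|u-B_\nu\|\leq\tau\}.
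\]
We call its minimizer $v_\nu$ on this set the \emph{corrected bubble}.

\begin{lemma}\label{corrected}
For large $\nu$ the corrected bubble exists and has the following properties.
\begin{enumerate}
\item[$(i)$] $\|v_\nu-B_\nu\|\to0$, $T_\nu v_\nu\to U$ locally uniformly, and $J'(v_\nu)$ vanishes on $\ker\Lambda_\nu$.
\item[$(ii)$] $v_\nu>0$ and $\LL v_\nu=(1+o(1))v_\nu^p$, with $o(1)$ uniform on $M$.
\item[$(iii)$] The numbers $\mathrm m_\nu\doteq\int_M\LL v_\nu$ satisfy $c\,\eps_\nu^{(n-2)/2}\leq\mathrm m_\nu\to0$, and $v_\nu/\mathrm m_\nu\to G_o$ in $C^1_{loc}(M\setminus\{o\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_j\in C_c^\infty(\RR^n)$ be dual to the $\zeta_j$. Adding to $B_\nu$ a combination of the $T_\nu^\sharp e_j$ with coefficients $o(1)$, we obtain a point of $\mathcal S_\nu$ at which $J'\to0$. By uniform convexity, $v_\nu$ exists and lies within $o(1)$ of this point. Thus $J'(v_\nu)=\sum c_{j,\nu}\Lambda_\nu^j$, and testing with $T_\nu^\sharp e_j$ shows $c_{j,\nu}\to0$. Now (L2) and (L1), applied to the equation of $T_\nu v_\nu$, give $(i)$.

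On the support of the $\zeta_j$, the function $T_\nu v_\nu$ is bounded below by a positive constant. The multiplier terms are therefore $o(1)(v_\nu)_+^p$ pointwise, so $\LL v_\nu=(1+o(1))(v_\nu)_+^p\geq0$. The maximum principle gives $(ii)$.

The lower bound for $\mathrm m_\nu$ follows by integrating over $|x|\leq\eps_\nu$, and $\mathrm m_\nu\to0$ because $v_\nu\rightharpoonup0$ and $p<2^*$. Away from $o$ we have $v_\nu\to0$ in $H^1_{loc}$, hence locally uniformly. Since $\mathrm m_\nu=\int R_gv_\nu\geq c\int v_\nu$, Harnack's inequality shows that $v_\nu/\mathrm m_\nu$ is locally bounded in $M\setminus\{o\}$. So $\LL v_\nu/\mathrm m_\nu\to0$ locally uniformly there, and these probability densities converge to $\delta_o$. Green's formula and (L1) give $(iii)$.
\end{proof}

\subsection{The second variation on the sphere}

Let $\gs$ be the round metric of scalar curvature $1$ on $\Sn$. If $h$ is a trace-free symmetric endomorphism field, the metric $\gs e^h$ has the same volume form as $\gs$.

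\begin{lemma}\label{second}
There are $\kappa_0,c,C>0$ depending only on $n$ with the following property. Let $h\in C^0\cap W^{1,n}$ be trace-free and symmetric, let $f^{\cf}\gs$ be a smooth Einstein metric, and suppose $\|h\|_{L^\infty}+\|f-1\|_{C^1}\leq\kappa_0$. Then
\[
E_{\gs e^h}(f)\leq E_{\gs}(f)+C\|\Div h\|_{L^2}^2-c\|h\|_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
Write \eqref{density} with the connection of $\gs$. It is a polynomial of degree two in $\nabla h$, with coefficients smooth in $h$. Taylor's formula gives
\[
E_{\gs e^h}(f)=E_{\gs}(f)+P_f(h)+Q_f(h)+O\bigl(\|h\|_{L^\infty}\|h\|_{H^1}^2\bigr),
\]
with $P_f$ linear, $Q_f$ quadratic and $|Q_f(h)-Q_1(h)|\leq C\|f-1\|_{C^1}\|h\|_{H^1}^2$. The left-hand side is the total scalar curvature of $f^{\cf}\gs e^h$. Einstein metrics are critical for volume-preserving variations, so $P_f=0$. The second variation formula \cite[Section 4.G]{Be} reads
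\[
Q_1(h)=\int_{\Sn}\Bigl(-\tfrac14|\nabla h|^2+\tfrac12|\Div h|^2-\tfrac1{2n(n-1)}|h|^2\Bigr)d\mu_{\gs}.
\]
The errors are absorbed when $\kappa_0$ is small.
\end{proof}

\section{The conformal Green function and the energy of a bubble}\label{sec4}

Let $g$ be in gauge with $\lambda(M,g)>0$. We call $(M,g)$ \emph{spherical} if, for some $o\in M$, there is an isometry of class $W^{2,s}_{loc}$ from $(M\setminus\{o\},G_o^{\cf}g)$ onto $\RR^n$. The goal of this section is the following.

\begin{theorem}\label{onebubble}
Let $v_\nu$ be the corrected bubbles of any frame and any sequence $\beta_\nu\to\Lambda U$. If $(M,g)$ is not spherical, there is $c>0$ such that $J(v_\nu)\leq c_*-c\,\eps_\nu^{n-2}$ for large $\nu$. If $(M,g)$ is the round sphere, then $J(v_\nu)\leq c_*$ for large $\nu$.
\end{theorem}

\subsection{Decompactification and test functions}

We first prove the inequality up to a small error. No gauge is assumed here, because we shall apply the result to perturbations of $g$.

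\begin{proposition}\label{almost}
Let $g$ be any $W^{1,s}$-metric with $\lambda(M,g)>0$. Fix a frame, a sequence $\beta_\nu\to\Lambda U$ and numbers $\tau,\eta>0$. For large $\nu$ there is $\psi\in H^1(M)$ with
\[
\Lambda_\nu\psi=\beta_\nu,\qquad\|\psi-B_\nu\|\leq\tau,\qquad J_g(\psi)\leq c_*+\eta\,\eps_\nu^{n-2}.
\]
\end{proposition}

\begin{proof}
We write $\eps=\eps_\nu$, $a\doteq1/\eps$ and $\sigma\doteq\eps^{(n-2)/2}$. We shall choose, in this order, a small closed neighborhood $\mathcal W$ of $U$ in $\mathcal B$, a large radius $\ell$, a large number $L$, and finally $\nu$. Put $\kappa\doteq\ell^{-\alpha}$. Constants $c,C$ are independent of $\ell,L,\nu$, and constants $C_\ell$ may depend on $\ell$ only. Fix a cut-off $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and let $\chi_\rho(z)\doteq\chi(|z|/\rho)$.

\medskip
\emph{Step 1: Decompactification.} Let $\hat M\doteq M\setminus\{o_\nu\}$. Choose a smooth positive function $\Gamma$ on $\hat M$ that equals $|x|^{2-n}$ for $|x|\leq\delta_0$ and has uniform bounds elsewhere. Put $\hat g\doteq\Gamma^{\cf}g$ and $z\doteq x/|x|^2$, and let $K\doteq\hat M\setminus\{|z|>\ell\}$. The matrix $\hat g(z)-\delta$ is the conjugate of $g(x)-\delta$ by the reflection in $x^\perp$. Moreover,
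\begin{equation}\label{morrey}
\|g-\delta\|_{L^\infty(|x|\leq\varrho)}+\varrho^\alpha\|\partial g\|_{L^s(|x|\leq\varrho)}\leq C\varrho^\alpha .
\end{equation}
Summing over dyadic annuli, we find $\|\hat g-\delta\|_{L^\infty}+\|\partial\hat g\|_{L^n}\leq C\kappa$ on $\{|z|\geq\ell\}$. The form $E_g$ is coercive by Lemma \ref{gauge}, and $|d\log\Gamma|\leq C/|x|$ near $o_\nu$. Hardy's inequality therefore gives
\begin{equation}\label{coerhat}
E_{\hat g}(\phi)=E_g(\Gamma\phi)\geq c\int_M\Gamma^2|d\phi|^2=c\|\phi\|_*^2\qquad\text{for }\phi\in\dot H^1(\hat M).
\end{equation}

\emph{Step 2: The transverse-traceless gauge.} For $W\in\mathcal B$ let $W_a(z)\doteq\sigma W(z/a)$. Identify $\Sn$ with $\RR^n_z\cup\{\infty\}$ so that $\gs=U_a^{\cf}\delta$, and put
\[
\gamma\doteq\delta+\chi_{\ell/2}\,(\hat g-\delta),\qquad\bar\gamma\doteq U_a^{\cf}\gamma .
\]
We claim that $\|\bar\gamma-\gs\|_{X^1}\leq C\kappa$, where $X^1$ is the space of tensors with one derivative in the Lorentz space $L^{n,1}$. In the coordinates $x$ we have $\gs=b^2\delta$ and $\bar\gamma-\gs=b^2k$, where $b$ is a multiple of $\eps/(\eps^2+|x|^2)$ and $k=\chi_{\ell/2}(g-\delta)$. Hence
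\[
|\nabla(\bar\gamma-\gs)|_{\gs}\leq Cb^{-1}\bigl(|\partial k|+(\eps+|x|)^{-1}|k|\bigr).
\]
Split the support into the ball of radius $\varrho=\eps$ and dyadic annuli of radii $\eps\leq\varrho\leq2/\ell$. On each piece $b$ is comparable to a constant, which cancels in the $L^{n,1}$-norm. By \eqref{morrey} and H\"older's inequality the piece contributes at most $C\varrho^\alpha$. Summation proves the claim.

Lemma \ref{slice} now gives a diffeomorphism $\Phi$ of $\Sn$ fixing $z=0$, a function $\omega$ and a trace-free $h$ with
\[
\Phi_*\bar\gamma=\omega^{\cf}\gs e^h,\qquad\Div_{\gs}h=0 .
\]
Equivalently, $\Phi_*\gamma=\omega_a^{\cf}e^h$ with $\omega_a\doteq\omega U_a/(U_a\circ\Phi^{-1})$. The estimates of that lemma are scale invariant. On $\{|z|\leq a\}$ they give $|\Phi(z)-z|\leq C\kappa|z|$ and show that $D\Phi-I$, $\omega_a-1$ and $h$ are $O(\kappa)$ in $L^\infty$, with derivatives $O(\kappa)$ in $L^n$.

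Let $\Psi$ be the identity on $K$, the map $z+\chi_\ell(\Phi(z)-z)$ for $\ell\leq|z|\leq2\ell$, and $\Phi$ beyond. It is a diffeomorphism of $M$ when $\kappa$ is small. Define on $\hat M$
\[
\tilde g\doteq\Theta^{\cf}\Psi_*g,\qquad\Theta\doteq\frac{\Gamma\circ\Psi^{-1}}{1+\chi_\ell(\omega_a-1)} .
\]
For $|z|\geq3\ell$ we have $\Theta=((\Gamma U_a)\circ\Phi^{-1})/(\omega U_a)$, so $\Theta$ is regular at $\Phi(\infty)$. By construction,
\begin{equation}\label{gtilde}
\tilde g=\hat g\ \text{ on }K,\qquad\tilde g=e^h\ \text{ for }|z|\geq3\ell,\qquad\|\tilde g-\delta\|_{L^\infty}+\|\partial\tilde g\|_{L^n}\leq C\kappa\ \text{ on }\{\ell\leq|z|\leq a\}.
\end{equation}
We measure the perturbation on a set $A$ by
\[
\mathcal N(A)\doteq\int_A\bigl(|\partial h|^2+|z|^{-2}|h|^2\bigr)dz .
\]

\emph{Step 3: Splitting the energy.} Let $\rho\geq3\ell$, and let $\phi\in\dot H^1(\hat M)$ be supported in $K\cup\{|z|\leq\rho\}$. They will be chosen in Step 4, independently of $W$, with $\rho$ and $\|\phi\|_*$ bounded as $\nu\to\infty$. For $W\in\mathcal W$ put $w\doteq W_a(0)$, which is comparable to $\sigma$, and
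\[
\tilde W\doteq w+\chi_{2\rho}(W_a-w),\qquad\tilde\psi\doteq\tilde W+w\phi,\qquad\psi_W\doteq(\Theta\tilde\psi)\circ\Psi\in H^1(M).
\]
By \eqref{cov}, $J_g(\psi_W)=J_{\tilde g}(\tilde\psi)$. Here energies near $z=\infty$ are read in the compactified metrics.

Set $h'\doteq\chi_\rho h$. Let $g'$ be the metric on $\hat M$ equal to $\tilde g$ on $K\cup\{|z|\leq\rho\}$ and to $e^{h-h'}$ for $|z|\geq\rho$. It is Euclidean for $|z|\geq2\rho$. With $A_\rho\doteq\{\rho\leq|z|\leq2\rho\}$, we claim that
\begin{equation}\label{split}
E_{\tilde g}(\tilde\psi)=E_{e^{h'}}(\tilde W)+w^2E_{g'}(1+\phi)+O\bigl(\sigma^2\mathcal N(A_\rho)\bigr),
\end{equation}
where the first energy on the right is taken on $\RR^n$. To see this, compare the densities \eqref{density}. In the region enclosed by $A_\rho$, the first term on the right vanishes and the second agrees with the left-hand side. Outside $A_\rho$ their roles are exchanged. On $A_\rho$ all three functions are constant, so only the terms quadratic in the derivatives of the metrics remain.

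The difference $\tilde W-W_a$ is supported in $|z|\leq4\rho$ and is $o(\sigma)$ in $C^1$. Hence $E_{e^{h'}}(\tilde W)=E_{\gs e^{h'}}(f)+o(\sigma^2)$, where $f\doteq W_a/U_a$. This function is smooth on $\Sn$, the metric $f^{\cf}\gs$ is round, and $\|f-1\|_{C^1}$ is small for small $\mathcal W$, independently of $a$. So Lemma \ref{second} applies. Since $\Div h=0$ and $U_a$ is comparable to $\sigma$ on $|z|\leq a$, we have
\[
\|\Div h'\|_{L^2(\gs)}^2\leq C\sigma^2\mathcal N(A_\rho),\qquad\|h'\|_{H^1(\gs)}^2\geq c\,\sigma^2\mathcal N(\{2\rho\leq|z|\leq a\}),
\]
the latter by Hardy's inequality. Also $E_{\gs}(f)=a_n\int|dW|^2$. Finally, $\det e^h=1$ gives
\[
\int\tilde\psi_+^{p+1}d\mu_{\tilde g}\geq\int_{|z|\geq4\rho}W_a^{p+1}dz=\int_{\RR^n}W^{p+1}-o(\sigma^2).
\]
Combining these with \eqref{split} and $J_0(W)\leq c_*$, we obtain, uniformly in $W\in\mathcal W$,
\begin{equation}\label{key}
J_g(\psi_W)\leq c_*+\frac{w^2}2E_{g'}(1+\phi)+\sigma^2\Bigl(C\mathcal N(A_\rho)-c\,\mathcal N(\{2\rho\leq|z|\leq a\})+o(1)\Bigr).
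\end{equation}

\emph{Step 4: The choice of $\rho$ and $\phi$.} Take first $\rho=3\ell$ and $\phi=0$. Then $|E_{g'}(1)|$ and $\mathcal N(\{|z|\leq6\ell\})$ are at most $C_\ell$. By \eqref{key}, there is a number $N_\ell$ such that $J_g(\psi_W)\leq c_*$ whenever $\nu$ is large and $\mathcal N(\{|z|\leq a\})\geq N_\ell$. In that case we keep this choice.

Suppose now that $\mathcal N(\{|z|\leq a\})<N_\ell$. The annuli $\{\rho/L\leq|z|\leq2\rho\}$ with $\rho=3\ell(4L)^j$, $1\leq j\leq N_\ell L^2+1$, are disjoint, and they lie in $\{|z|\leq a\}$ for large $\nu$. We choose $\rho$ among these values so that
\begin{equation}\label{neck}
\mathcal N(\{\rho/L\leq|z|\leq2\rho\})\leq L^{-2}.
\end{equation}
The metrics $g'$ and $\hat g$ agree on $K$. Outside $K$, both differ from $\delta$ by $O(\kappa)$ in $L^\infty$ and have derivatives $O(\kappa)$ in $L^n$. For large $\ell$, \eqref{coerhat} thus gives $E_{g'}\geq\frac c2\|\cdot\|_*^2$. On the end, the density of $E_{g'}(1,\varphi)$ is bounded by $C(|\partial g'||d\varphi|+|\partial g'|^2|\varphi|)$, so its integral over a set $A$ is at most $C\|\partial g'\|_{L^2(A)}\|\varphi\|_*$. The bound on $\mathcal N$ therefore yields $|E_{g'}(1,\varphi)|\leq C_\ell\|\varphi\|_*$. By Lemma \ref{varpmt}, there is $\phi_0$ with
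\[
E_{g'}(1+\phi_0,\cdot)=0,\qquad\|\phi_0\|_*\leq C_\ell,\qquad E_{g'}(1+\phi_0)\leq0 .
\]
Let $\xi$ vanish on $K\cup\{|z|\leq\rho/L\}$, equal $1$ for $|z|\geq\rho$, and be affine in $\log|z|$ in between. Put $\phi\doteq(1-\xi)\phi_0$. Using the equation for $\phi_0$ twice, then \eqref{neck} and Hardy's inequality, we find
\begin{align*}
E_{g'}(1+\phi)&=E_{g'}(1+\phi_0)+E_{g'}(\xi\phi_0)\\
&\leq-E_{g'}(1,\xi^2\phi_0)+a_n\int|d\xi|^2\phi_0^2\,d\mu_{g'}\leq C_\ell\bigl(L^{-1}+(\log L)^{-2}\bigr).
\end{align*}
For $L$ large in terms of $\ell$ and $\eta$, \eqref{key} now gives $J_g(\psi_W)\leq c_*+\eta\sigma^2$ for all $W\in\mathcal W$ and large $\nu$.

\medskip
\emph{Step 5: The constraint.} The Kelvin transform $W^*(y)\doteq|y|^{2-n}W(y/|y|^2)$ is an involution of $\mathcal B$ fixing $U$. For $|z|\geq5\rho$ we have
\[
\psi_W=\Gamma U_a\cdot(f/\omega)\circ\Phi,\qquad T_\nu^\sharp W^*=\Gamma U_a\cdot f .
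\]
On the rest of $M$ both functions tend to zero in $H^1$. The function $\Gamma U_a$ is the conformal factor of $\gs$ in the coordinates $x$, and $\|(f/\omega)\circ\Phi-f\|_{H^1(\gs)}\leq C\kappa$ by Lemma \ref{slice}. Therefore
\begin{equation}\label{close}
\sup_{W\in\mathcal W}\|\psi_W-T_\nu^\sharp W^*\|\leq C\kappa+o(1).
\end{equation}
Choose $\mathcal W$ so that $\|T_\nu^\sharp W^*-B_\nu\|\leq\tau/2$ on it, and so that $W\mapsto\Lambda W^*$ maps it diffeomorphically onto a closed ball of some radius $\tau'$ around $\Lambda U$. For large $\ell$ and $\nu$, \eqref{close} gives $\|\psi_W-B_\nu\|\leq\tau$ and $|\Lambda_\nu\psi_W-\Lambda W^*|\leq\tau'/2$. The map $W\mapsto\Lambda_\nu\psi_W$ is continuous, so by Brouwer's theorem it takes the value $\beta_\nu$.
\end{proof}

\subsection{Rigidity}

For a smooth symmetric tensor $k$ with compact support in $M\setminus\{o\}$, the difference $(E_{g+tk}-E_g)(G_o)$ is well defined by locality. Let $\mathcal R(k)$ be its derivative at $t=0$. As in the rigidity part of the PMT \cite{SY1}, this first variation detects the Ricci tensor.

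\begin{lemma}\label{rigid}
Let $g$ be in gauge with $\lambda(M,g)>0$.
\begin{enumerate}
\item[$(i)$] If $\mathcal R(k)=0$ for some $o$ and all such $k$, then $(M,g)$ is spherical.
\item[$(ii)$] If $(M,g)$ is spherical, there is a linear isometry of $H^1(\Sn)$ onto $H^1(M)$ that identifies the non-negative functions and carries $J_{\gs}$ to $J_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ The metric $\check g\doteq G_o^{\cf}g$ is $W^{1,s}_{loc}$ on $M\setminus\{o\}$. By \eqref{cov}, $\mathcal R(k)$ is the first variation of its total scalar curvature in the direction $G_o^{\cf}k$. These directions are dense among compactly supported $W^{1,s}$ tensors, so $\mathrm{Ric}_{\check g}=0$ as a distribution.

Harmonic coordinates for $\check g$ exist and are of class $W^{2,s}$ \cite[Chapter 3, \S9]{Ta}. In them the equation reads $\partial_a(\check g^{ab}\partial_b\check g_{ij})=Q_{ij}(\check g,\partial\check g)$, with $Q$ quadratic in $\partial\check g$ \cite{DK}. Since $s>n$, elliptic bootstrapping shows that $\check g$ is smooth in the harmonic atlas. By Lemma \ref{green}, $\check g$ converges uniformly to a constant multiple of $\delta$ as $|z|\to\infty$. It is therefore complete, with asymptotic volume ratio $1$. The equality case of the Bishop--Gromov inequality gives an isometry $Y$ onto $\RR^n$.

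$(ii)$ Given such an isometry, $|Y|$ is comparable to $|x|^{-1}$ near $o$. Hence $F\doteq G_o\cdot(U\circ Y)$ is bounded between positive constants, and $Y^*\gs=F^{\cf}g$ with $\gs=U^{\cf}\delta$. By \eqref{cov}, $u\mapsto F\cdot(u\circ Y)$ has the required properties on functions vanishing near $\infty$ and $o$, respectively. Such functions are dense in both spaces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onebubble}]
On the round sphere, stereographic projection transplants each $W\in\mathcal W$ to a function $\psi_W$ with $J(\psi_W)=J_0(W)\leq c_*$ and $\|\psi_W-T_\nu^\sharp W\|\to0$ uniformly in $W$. As in Step 5 above, one of these lies in $\mathcal S_\nu$, so $J(v_\nu)\leq c_*$.

Suppose that $(M,g)$ is not spherical. By Lemma \ref{rigid} there is $k$ with $\mathcal R(k)=2$. Let $J_t$ be the functional of $g+tk$ for small $t>0$. This metric has positive Yamabe invariant, and it equals $g$ near $o$. Proposition \ref{almost} gives $\psi_\nu\in\mathcal S_\nu$ with $J_t(\psi_\nu)\leq c_*+\eta\eps_\nu^{n-2}$.

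Since $J_t''-J''=O(t)$ on bounded sets, $J_t$ is still uniformly convex on $\mathcal S_\nu$. By Lemma \ref{corrected}, $J'(v_\nu)(\psi_\nu-v_\nu)=0$, and $v_\nu/\mathrm m_\nu\to G_o$ in $C^1$ on the support of $k$. Consequently
\[
\|J_t'(v_\nu)-J'(v_\nu)\|\leq Ct\,\mathrm m_\nu,\qquad J_t(v_\nu)-J(v_\nu)=\mathrm m_\nu^2\bigl(t+O(t^2)+o(1)\bigr).
\]
Convexity gives
\[
J_t(\psi_\nu)\geq J_t(v_\nu)-Ct\,\mathrm m_\nu\|\psi_\nu-v_\nu\|+c\|\psi_\nu-v_\nu\|^2\geq J(v_\nu)+\mathrm m_\nu^2\bigl(t-Ct^2-o(1)\bigr).
\]
Fix $t$ with $Ct\leq\frac12$. As $\mathrm m_\nu^2\geq c\,\eps_\nu^{n-2}$, the theorem follows on taking $\eta$ small.
\end{proof}

\section{The Yamabe Flow}\label{sec5}

\subsection{The \L ojasiewicz inequality}

We use an inequality of Bahri and Coron \cite{BC}. With $\vartheta\doteq\min\{2,2^{p-1}\}>1$,
\begin{equation}\label{bc}
\Bigl(\sum_kt_k\Bigr)^{p+1}\geq\sum_kt_k^{p+1}+\vartheta\,\frac{p+1}2\sum_{k\neq l}t_k^pt_l\qquad\text{for }t_k\geq0 .
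\end{equation}
Indeed, $(t+t')^{p+1}-t^{p+1}-t'^{\,p+1}=p(p+1)\int_0^t\int_0^{t'}(x+y)^{p-1}dy\,dx$. This is superadditive in $t$, which reduces \eqref{bc} to two terms. That case follows from $(x+y)^{p-1}\geq\frac\vartheta2(x^{p-1}+y^{p-1})$.

\begin{proof}[Proof of Theorem \ref{B}]
By Lemmas \ref{gauge} and \ref{rigid}, we may assume that $g$ is in gauge and that $(M,g)$ is either not spherical or the round sphere. Suppose that the assertion fails for $\theta=1/\nu$ at a function $u_\nu$. Then $J(u_\nu)\to c$, $d_\nu\doteq\|J'(u_\nu)\|\to0$ and $J(u_\nu)-c>d_\nu^{1+1/\nu}$. We reach a contradiction by showing that, along a subsequence,
\begin{equation}\label{goal}
J(u_\nu)-c\leq Cd_\nu^{1+\theta_0}\qquad\text{for some }\theta_0\in(0,1).
\end{equation}
Apply Lemma \ref{struwe}. From now on we drop the index $\nu$ and denote generic small constants by $c_1,c_2,\dots$

\medskip
\emph{Step 1: The weak limit.} Suppose $u_\infty>0$. For small $b\in\RR^N$ consider the system
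\begin{equation}\label{ls}
\LL\bar u-\bar u^p=\sum_i\mu_i\,u_\infty^{p-1}\varphi_i,\qquad\Lambda_0(\bar u-u_\infty)=b,
\end{equation}
for $(\bar u,\mu)\in C^0(M)\times\RR^N$. After applying $\LL^{-1}$, it is analytic near $(u_\infty,0)$. Its linearization is Fredholm of index zero, and injective by \eqref{gap0}. So there is an analytic family of solutions $\bar u_b\in C^1(M)$ with $\bar u_0=u_\infty$, and $F(b)\doteq J(\bar u_b)-J(u_\infty)$ is analytic. By the inequality of \L ojasiewicz \cite{Lo},
\begin{equation}\label{loj}
|F(b)|\leq C|\nabla F(b)|^{1+\theta_0}\qquad\text{near }b=0
\end{equation}
for some $\theta_0\in(0,1)$. We take $b\doteq\Lambda_0(u-u_\infty)\to0$ and $v_0\doteq\bar u_b$. If $u_\infty=0$, we put $v_0=0$ and $F=0$.

\medskip
\emph{Step 2: The interaction.} For $1\leq k\leq m$, let $v_k$ be the corrected bubble of the $k$-th frame with $\beta=\Lambda_ku$, which tends to $\Lambda U$. Put
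\[
v\doteq\sum_{k=0}^mv_k,\qquad w\doteq u-v,\qquad I\doteq\sum_{k\neq l}\int_Mv_k^pv_l .
\]
Then $\|w\|\to0$ and $I\to0$. By Lemma \ref{corrected} and \eqref{ls}, $\LL v_k=(1+o(1))v_k^p$ for every $k\geq0$. Hence $\sum_{k\neq l}E_g(v_k,v_l)=(1+o(1))I$. Using \eqref{bc} and then Theorem \ref{onebubble}, we obtain
\begin{equation}\label{Jv}
J(v)\leq\sum_{k=0}^mJ(v_k)-\frac{\vartheta-1-o(1)}2\,I\leq c+F(b)-c_1I .
\end{equation}

\emph{Step 3: Comparison with $u$.} By construction $\Lambda_kw=-\sum_{l\neq k}\Lambda_kv_l$. The functions that define $\Lambda_k$ are bounded pointwise by $Cv_k^p$, by Lemma \ref{corrected}$(i)$ when $k\geq1$. So $|\boldsymbol\Lambda w|\leq CI$. Taylor's formula at $u$ and Lemma \ref{coercive} give
\[
J(v)\geq J(u)-d\|w\|+c_2\|w\|^2-CI^2 .
\]
Together with \eqref{Jv}, this yields for large $\nu$
\begin{equation}\label{main}
J(u)-c+c_3\bigl(\|w\|^2+I\bigr)\leq F(b)+Cd^2 .
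\end{equation}
If $F(b)\leq d^2$, then \eqref{goal} holds. This covers the case $u_\infty=0$.

\medskip
\emph{Step 4: The reduced functional.} It remains to consider $F(b)>d^2$. As $J(u)>c$, \eqref{main} gives $\|w\|^2+I\leq CF(b)$. Let $\varphi\doteq\partial\bar u_b/\partial b_i$, which is bounded in $C^1$, so that $\partial_iF(b)=J'(v_0)\varphi$. Differentiating \eqref{ls} shows that $J''(v_0)(\varphi,\cdot)$ vanishes on $\ker\Lambda_0$, which contains $u-v_0$. Therefore
\[
J'(u)\varphi-\partial_iF(b)=-\int_M\bigl(u^p-v_0^p-pv_0^{p-1}(u-v_0)\bigr)\varphi .
\]
Since $v_0$ lies between positive constants, the integrand is bounded by $C\Omega(|u-v_0|)$, where $\Omega(t)\doteq t^2$ for $t\leq1$ and $\Omega(t)\doteq t^p$ for $t\geq1$. The function $\Omega$ is increasing and doubling, and $u-v_0=w+\sum_{k\geq1}v_k$. Moreover,
\[
\int_M\Omega(|w|)\leq\int_M\bigl(w^2+|w|^{p+1}\bigr)\leq C\|w\|^2,\qquad\int_M\Omega(v_k)\leq\int_M(v_k+v_k^p)\leq CI,
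\]
where the last bound again uses the lower bound on $v_0$. Thus $|\nabla F(b)|\leq C(d+F(b))$. By \eqref{loj}, $F(b)\leq C(d+F(b))^{1+\theta_0}$, and $F(b)\to0$ allows us to absorb the last term. So $F(b)\leq Cd^{1+\theta_0}$, and \eqref{main} gives \eqref{goal}.
\end{proof}

\subsection{Existence and uniqueness}

Let $g_0=u_0^{\cf}g$ have unit volume, with $g$ in gauge. The Yamabe invariant may now have any sign.

\begin{definition}\label{defflow}
A Yamabe flow issuing from $g_0$ is a family $g(t)=u(t)^{\cf}g$ of unit volume, where $u$ is positive and continuous on $M\times[0,\infty)$, $u(0)=u_0$,
\[
u\in C^0\bigl([0,\infty);H^1(M)\bigr),\qquad\partial_tu\in L^2_{loc}\bigl([0,\infty);L^2(M)\bigr),
\]
and \eqref{flowu} holds in $H^{-1}(M)$ for almost every $t$.
\end{definition}

We write $R\doteq u^{-p}\LL u$ for the scalar curvature of $g(t)$, and $D(t)^2\doteq\int_M(R-r)^2u^{p+1}$.

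\begin{proposition}\label{exist}
There is a unique Yamabe flow issuing from $g_0$, and it has the following properties.
\begin{enumerate}
\item[$(i)$] The function $r$ is bounded, $r'=-\frac{n-2}2D^2$, and $\partial_t\log u\leq C$ for $t\geq1$.
\item[$(ii)$] For each $t>0$, $R(t)$ is bounded and $u(t)\in C^{1,\alpha}(M)$.
\item[$(iii)$] If $u$ is bounded on $M\times[0,\infty)$, then $u^{-1}$ and $R$ are bounded for $t\geq1$ and $D(t)\to0$. This hypothesis holds when $\lambda(M,g)\leq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Smooth approximations.} Approximate $g$ and $u_0$ in $W^{1,s}$ by smooth $g_j$ and $u_{0,j}$ with $\int u_{0,j}^{p+1}d\mu_{g_j}=1$. Approximate $R_g$ uniformly by smooth functions $V_j$, taking $V_j=R_g$ when $\lambda(M,g)\leq0$. Equation \eqref{flowu} for the operator $-a_n\Delta_{g_j}+V_j$ is a rescaling of a quasilinear parabolic equation, so it has a smooth short-time solution. Omitting the index $j$, the usual computation gives
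\begin{equation}\label{evol}
\partial_t\log u=\tfrac{n-2}4(r-R),\qquad\partial_tR=(n-1)\Delta_{g(t)}R+R(R-r),\qquad r'=-\tfrac{n-2}2D^2 .
\end{equation}
All bounds below are independent of $j$. We have $-\|V\|_{L^{n/2}}\leq r\leq r(0)$, so the maximum principle gives $R\geq-C(1+1/t)$. Moreover, $R\geq Vu^{1-p}$ at a spatial maximum of $u$, and $R\leq Vu^{1-p}$ at a spatial minimum.

If $V$ is a non-positive constant, it follows that $\max u/\min u$ does not increase \cite{Ye}. The volume constraint then bounds $u$ and $u^{-1}$ for all time.

If $V>0$, it follows that $u\leq Ce^{Ct}$ and $\frac d{dt}(\min u)^{p-1}\geq-C$. The latter bounds $u^{-1}$ on some interval $[0,t_0]$. For $t\geq t_0$ we have $\LL u\geq-Cu^p$ and $\int u\geq(\max u)^{-p}$. So the weak Harnack inequality bounds $\min u(t)$ from below in terms of $\max u(t)$ alone.

On bounded time intervals, $u^p$ therefore solves a uniformly parabolic divergence-form equation with bounded source. It is uniformly H\"older continuous, up to $t=0$ \cite{LSU,SC}. By Schauder theory the smooth solutions exist for all time.

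\medskip
\emph{Step 2: The curvature bound.} Let $0<t_1<t_2\leq t_1+1$. Suppose that on $[t_1,t_2]$ we control $u$, $u^{-1}$, a lower bound for $R$, and the $\beta$-H\"older norm of $u$ in time. For a suitable constant $C'$, the function $P\doteq R+C'\geq1$ satisfies
\[
\partial_tP\leq(n-1)\Delta_{g(t)}P+CP^2,\qquad|\partial_t\log u|\leq CP .
\]
Let $(t-t_1)P$ attain its maximum at $(x_*,t_*)$, and put $\varrho^{-2}\doteq P(x_*,t_*)$. If this maximum is at least $2$, then $P\leq2\varrho^{-2}$ on $M\times[t_*-\varrho^2,t_*]$. Moser's local maximum estimate at scale $\varrho$ and the first equation in \eqref{evol} give
\[
\varrho^{-2}\leq C\varrho^{-n-2}\int_{B_\varrho(x_*)}\int_{t_*-\varrho^2}^{t_*}P\,dt\,d\mu\leq C\varrho^{-2}(\varrho^2+\varrho^{2\beta}).
\]
Hence $\varrho$ is bounded from below. In either case $(t-t_1)P\leq C$. On an interval where $R$ is bounded, \eqref{evol} also gives $(D^2)'\leq CD^2$.

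\medskip
\emph{Step 3: The limit.} A subsequence converges locally uniformly on $M\times[0,\infty)$. By Step 2 and (L1), it converges in $C^1(M)$ for each $t>0$. By \eqref{evol}, the time derivatives are bounded in $L^2_{loc}([0,\infty);L^2)$. The limit therefore solves \eqref{flowu}, with $\partial_tu$ and $\LL u$ in that space. This implies $u\in C^0([0,\infty);H^1)$ and $r'=2\int\LL u\,\partial_tu$. Thus $(i)$ and $(ii)$ hold.

If $u$ is bounded, the approximations obey the same bound, up to a factor $2$, on any given finite interval once $j$ is large. The constants of Steps 1 and 2 on $[t-1,t]$ are then independent of $t\geq2$. In the limit we obtain the bounds in $(iii)$ and $D(t)^2\leq C\bigl(r(t-1)-r(t)\bigr)\to0$.

\medskip
\emph{Step 4: Uniqueness.} Let $u_1,u_2$ be two solutions and put $H\doteq u_1^p-u_2^p$ and $\|H\|_{-1}^2\doteq\int H(1-a_n\Delta_g)^{-1}H$. We have $r_1-r_2=\int(u_1-u_2)\LL(u_1+u_2)$. So on bounded time intervals
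\[
\frac d{dt}\|H\|_{-1}^2\leq-c\|u_1-u_2\|_{L^2}^2+C\bigl(1+\|\LL(u_1+u_2)\|_{L^2}\bigr)\|u_1-u_2\|_{L^2}\|H\|_{-1}.
\]
The factor in parentheses is square integrable in time. The inequalities of Young and Gronwall give $H=0$.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{A}]
In view of Proposition \ref{exist}, only convergence remains to be shown. Let $r_\infty\doteq\lim r(t)$. In the first two steps we assume $\lambda(M,g)>0$, so that $r_\infty>0$.

\medskip
\emph{Step 1: Convergence in $L^{2^*}$.} The function $\bar u\doteq r^{1/(p-1)}u$ satisfies $J(\bar u)=\frac1nr^{n/2}$. By the inequalities of Sobolev and H\"older,
\[
\|J'(\bar u)\|\leq C\|(R-r)u^p\|_{L^{(p+1)/p}}\leq CD .
\]
Apply Theorem \ref{B} with $c=\frac1nr_\infty^{n/2}$. It gives $r-r_\infty\leq CD^{1+\theta}$ for large $t$ when $D(t)$ is small, and this inequality is trivial otherwise. As long as $r>r_\infty$, it follows that
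\[
-\frac d{dt}(r-r_\infty)^{\frac\theta{1+\theta}}\geq c_1D ,
\]
while $D=0$ once $r=r_\infty$. So $\int_0^\infty D\,dt<\infty$. Since $\|\partial_tu^{(p+1)/2}\|_{L^2}=\frac n4D$, the functions $u(t)$ converge in $L^{2^*}$.

\medskip
\emph{Step 2: A uniform bound.} We use the potential $Z\doteq\LL^{-1}(u^p)>0$, as Bonforte and V\'azquez \cite{BoV} do for nonlinear diffusions. It satisfies $\partial_tZ=\frac{n+2}4(rZ-u)$, so $\int_t^{t+1}u\,dt'\leq CZ(t)$ pointwise. Together with $\partial_t\log u\leq C$, this gives
\begin{equation}\label{dual}
u(t+1)\leq C\,\LL^{-1}\bigl(u(t)^p\bigr)\qquad\text{for }t\geq1 .
\end{equation}
Fix $l>\frac{np}2$ and define $l_0>1$ by $\frac1{l_0}=\frac1l+\frac2n$. By (L3), $\LL^{-1}$ maps $L^{l_0}$ to $L^l$ and $L^{l/p}$ to $L^\infty$. By Step 1, for any $\eta>0$ and all large $t$, the function $u(t)^{p-1}$ is at most a constant $C_\eta$ plus a function of $L^{n/2}$-norm less than $\eta$. Taking $\eta$ small and interpolating $L^{l_0}$ between $L^1$ and $L^l$, we obtain from \eqref{dual}
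\[
\|u(t+1)\|_{L^l}\leq C\eta\|u(t)\|_{L^l}+CC_\eta\|u(t)\|_{L^{l_0}}\leq\tfrac12\|u(t)\|_{L^l}+C .
\]
So $u(t)$ is bounded in $L^l$, and then in $L^\infty$ by \eqref{dual}.

\medskip
\emph{Step 3: Conclusion.} For any sign of $\lambda(M,g)$, Proposition \ref{exist}$(iii)$ now applies. By (L1), the family $\{u(t)\}_{t\geq1}$ is bounded in $C^{1,\alpha}$, and $R\to r_\infty$ in $L^l$ for every $l<\infty$. Each limit point as $t\to\infty$ is a positive solution of $\LL u=r_\infty u^p$ of unit volume. It is unique by Step 1 if $\lambda(M,g)>0$. If $\lambda(M,g)\leq0$, the maximum principle shows that it is constant, so it is again unique. Hence $u(t)$ converges in $C^1$, and $g(t)$ converges in $W^{1,s}$ to a metric of scalar curvature $r_\infty$.

Finally, let $g_0\in W^{2,q}$ with $q>\frac n2$. Then $g_0\in W^{1,s}$ for some $s>n$. Write $g(t)=\tilde u^{\cf}g_0$. We have shown that $\tilde u$ and $\LL_{g_0}\tilde u=R\tilde u^p$ converge in $L^q$. By \cite[Lemma 3.5 and Theorem 3.6]{ACR1}, a bounded function $\varphi$ with $\LL_{g_0}\varphi\in L^q$ lies in $W^{2,q}$ and satisfies $\|\varphi\|_{W^{2,q}}\leq C(\|\LL_{g_0}\varphi\|_{L^q}+\|\varphi\|_{L^q})$. So $\tilde u(t)$ converges in $W^{2,q}$.
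\end{proof}

\appendix
\section{Sobolev diffeomorphisms of the sphere}

Let $X^k$ be the space of tensor fields on $(\Sn,\gs)$ whose derivatives of order at most $k$ lie in the Lorentz space $L^{n,1}$. By a theorem of Stein \cite{St}, $X^1\hookrightarrow C^0\cap W^{1,n}$. We need the following version of Ebin's slice theorem \cite{Eb} in this scale-invariant class.

\begin{lemma}\label{slice}
There are $\kappa_0,C>0$ depending only on $n$ with the following property. Let $\|\bar\gamma-\gs\|_{X^1}\leq\kappa\leq\kappa_0$ and $P\in\Sn$. Then there are a diffeomorphism $\Phi$ fixing $P$, a positive function $\omega$ and a trace-free symmetric $h$ such that
\[
\Phi_*\bar\gamma=\omega^{\cf}\gs e^h,\qquad\Div_{\gs}h=0,
\]
\[
\|\Phi-\mathrm{id}\|_{C^1\cap W^{2,n}}+\|\omega-1\|_{C^0\cap W^{1,n}}+\|h\|_{C^0\cap W^{1,n}}\leq C\kappa .
\]
\end{lemma}

\begin{proof}
For a small vector field $\xi\in X^2$, the map $\Phi(y)\doteq\exp_y\xi(y)$ is a $C^1$-diffeomorphism. The first identity then determines $\omega$ and a trace-free $h$. Put
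\[
\mathcal F(\bar\gamma,\xi)\doteq(D\Phi)^{-1}\bigl[(\Div h)\circ\Phi\bigr].
\]
In coordinates, $h\circ\Phi$ is a smooth function of $(y,\bar\gamma,\xi,\partial\xi)$. By the chain rule, $\mathcal F$ is affine in $(\partial\bar\gamma,\partial^2\xi)$, with coefficients that are smooth functions of the same variables. Since $X^1\hookrightarrow C^0$, the map $\mathcal F:X^1\times X^2\to L^{n,1}$ is smooth near $(\gs,0)$, where it vanishes.

Its derivative in $\xi$ at that point is $-\Div\mathcal D$, where $\mathcal D\xi$ is the trace-free part of the Lie derivative of $\gs$ along $\xi$. This operator is elliptic and self-adjoint, and its kernel is the space $\mathcal K$ of conformal Killing fields. By the $L^l$-theory and real interpolation, it is an isomorphism from $X^2\cap\mathcal K^\perp$ onto $L^{n,1}\cap\mathcal K^\perp$. The implicit function theorem gives $\xi$ with $\|\xi\|_{X^2}\leq C\kappa$ and $Y\doteq\mathcal F(\bar\gamma,\xi)\in\mathcal K$.

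Thus $\Div h=\Phi_*Y$. As $h$ is trace-free, $\int\langle\Div h,Y\rangle\,d\mu_{\gs}=0$. On the other hand, $\|\Phi_*Y-Y\|_{L^2}\leq C\kappa\|Y\|_{L^2}$ because $\mathcal K$ is finite-dimensional. Hence $Y=0$ for small $\kappa$. The estimates follow from the bound on $\xi$. Composing $\Phi$ with a rotation of size $O(\kappa)$ makes it fix $P$ and preserves all the other conclusions.
\end{proof}

\end{document}
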